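\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\partial_\nu^s}
\numberwithin{equation}{section}

\title{Dahlberg's theorem for the fractional Laplacian:\\ boundary traces, optimal exponents and a geometric characterization}
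\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the Green function of the fractional Laplacian, or of a symmetric $2s$-stable operator with comparable kernel, and let $\delta$ be the distance to the boundary. We prove that in a bounded Lipschitz domain $G/\delta^s$ has a positive non-tangential limit at almost every boundary point, and that this limit satisfies a reverse-H\"older inequality with an exponent larger than $2$. We then find all exponents $p$ for which the exterior reverse-H\"older inequality of Colombo, Fern\'andez-Real and Ros-Oton holds in every Lipschitz domain. For the natural weight the range is $p\le 1+1/s$, except in the plane with $s>1/2$, where it is $p\le 4-2s$. This gives the optimal range of $L^q$-solvability for the Dirichlet problem. Finally, for open sets with Ahlfors regular boundary, we show that $A_\infty$-type bounds for $G/\delta^s$ are equivalent to the two-sided corkscrew condition, with no connectivity assumption. The main new step is an estimate, linear in the $\beta$-numbers of the boundary, for the measure obtained as a limit of $(G/\delta^s)^2$.
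\end{abstract}

\section{Introduction}

Dahlberg's theorem \cite{Dah} says that the normal derivative of the Green function of a Lipschitz domain is positive almost everywhere on the boundary and satisfies a reverse-H\"older inequality with exponent $2$. The exponent can be raised a little in each domain, but not in the whole class. The $A_\infty$ part of the theorem was extended to chord-arc domains in \cite{DJ,Sem}. Among open sets with Ahlfors regular boundary and interior corkscrews, those whose harmonic measure is quantitatively absolutely continuous were characterized in \cite{AHMMT}.

A nonlocal version of Dahlberg's theorem was recently found by Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR}. Let $n\ge2$, $s\in(0,1)$, and
\begin{equation}\label{eq:L}
\LL u(x)={\rm P.V.}\int_{\R^n}\big(u(x)-u(x+z)\big)K(z)\,dz,\qquad \Lambda^{-1}\le |z|^{n+2s}K(z)\le\Lambda,
\end{equation}
where $K$ is measurable, even and homogeneous of degree $-n-2s$. The model case is $\LL=(-\Delta)^s$. For a bounded open set $\Omega$ and $x_0\in\Omega$, let $G^{x_0}$, $\omega^{x_0}$ and $P^{x_0}$ be the Green function, the harmonic measure and the Poisson kernel of $\LL$. Put $\delta=\dist(\cdot,\partial\Omega)$ and
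\[
d\sigma_\beta=(1-\beta)\frac{\delta^{-\beta}}{1+\delta^{n+2s-\beta}}\,\one_{\Omega^c}\,dy,\qquad \beta<1 .
\]
The main theorem of \cite{CFR} is that, in a bounded Lipschitz domain,
\begin{equation}\label{eq:RH}
\left(\fint_B\Big(\frac{d\omega^{x_0}}{d\sigma_\beta}\Big)^p d\sigma_\beta\right)^{1/p}\le C\,\frac{\omega^{x_0}(B)}{\sigma_\beta(B)}\qquad\text{for all balls $B$ centered on $\partial\Omega$}
\end{equation}
when $p=2$ and $\beta=s$. It is extended there to $\beta\in(2s-1,s]$ and, by a Gehring lemma, to $p$ below an unspecified $p_0>2$. The proof rests on a two-sided bound for the mean of $(G^{x_0}/\delta^s)^2$ over the level sets of $\delta$. Three questions remain:
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Does $G^{x_0}/\delta^s$ have boundary values, and are they nonzero almost everywhere?}
\item \emph{For which $p$ and $\beta$ does \eqref{eq:RH} hold in all Lipschitz domains?}
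\item \emph{What is the exact geometric condition behind such estimates?}
\end{enumerate}
We answer the first two, and the third for sets with Ahlfors regular boundary.

Question (i) is not settled by the square estimate. That estimate shows that the measures $(G^{x_0}/\delta^s)^2\,d\mathcal H^{n-1}$ on the level sets accumulate at doubling measures on $\partial\Omega$, and a doubling measure can be singular. For the Laplacian, conservation of flux also controls the first power of $G^{x_0}/\delta$, and two different moments force absolute continuity. When $s<1$ the flux is absorbed by the whole exterior, and this argument is not available.

\subsection{Main results and relation to previous work}

Let $\sigma$ be the restriction of $\mathcal H^{n-1}$ to $\partial\Omega$, and $\Delta_r(\xi)=B_r(\xi)\cap\partial\Omega$. A limit at $\xi\in\partial\Omega$ is \emph{non-tangential} if it is taken along $|x-\xi|\le N\delta(x)$, for every $N$. We measure the size of $G^{x_0}/\delta^s$ at location $\xi$ and scale $r$ by
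\[
k^{x_0}(\xi,r)\coloneqq r^s\int_{\R^n}\frac{G^{x_0}(y)}{(r+|y-\xi|)^{n+2s}}\,dy .
\]
Away from the pole, this is comparable to $G^{x_0}/\delta^s$ at any interior corkscrew point for $(\xi,r)$, and to $\delta^sP^{x_0}$ at any exterior one (Lemma \ref{lem:basic}). For a unit vector $\nu$ we set $b(\nu)=\int(z\cdot\nu-1)_+^sK(z)\,dz$. For the fractional Laplacian $b\equiv\Gamma(1+s)/\Gamma(1-s)$.

\begin{thm}[Dahlberg's theorem on the boundary]\label{thm:boundary}
Let $\Omega$ be a bounded Lipschitz domain with unit normal $\nu$, and let $x_0\in\Omega$. For $\sigma$-a.e.\ $\xi$ the non-tangential limits
\begin{equation}\label{eq:limits}
\dn G^{x_0}(\xi)\coloneqq\lim_{\Omega\ni x\to\xi}\frac{G^{x_0}(x)}{\delta(x)^s},\qquad \lim_{\overline\Omega^c\ni y\to\xi}\delta(y)^sP^{x_0}(y)=b(\nu(\xi))\,\dn G^{x_0}(\xi)
\end{equation}
exist and lie in $(0,\infty)$. There are $\eta,r_0>0$ such that, if $\xi\in\partial\Omega$, $r<r_0$ and $|x_0-\xi|\ge10r$, then
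\begin{equation}\label{eq:moments}
\left(\fint_{\Delta_r(\xi)}(\dn G^{x_0})^p\,d\sigma\right)^{1/p}\approx k^{x_0}(\xi,r)\approx\frac{\omega^{x_0}(B_r(\xi))}{r^{n-s}}\qquad\forall p\in[-\eta,2+\eta]\setminus\{0\}.
\end{equation}
The same holds with $\sup_{t\le r}k^{x_0}(\cdot,t)$ or $\inf_{t\le r}k^{x_0}(\cdot,t)$ in place of $\dn G^{x_0}$. All constants depend only on $n,s,\Lambda$ and the Lipschitz character. For each $p>2$ there is a bounded Lipschitz domain in which $\dn G^{x_0}\notin L^p(\sigma)$.
\end{thm}

In particular $\dn G^{x_0}$ is an $A_\infty$ weight. The level set estimate \cite[Theorem 3.3]{CFR} corresponds to $p=2$ and a fixed $t$. We do not use it, so our argument also gives a new proof of it.

The second theorem gives the exact range in \eqref{eq:RH}. Set
\[
\theta\coloneqq\min\Big\{s,\frac{n-1}2\Big\},\qquad \tau\coloneqq 1-\beta+p(\beta-s).
\]

\begin{thm}[Optimal reverse-H\"older exponents]\label{thm:RH}
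Let $p\in(1,\infty)$ and $\beta<1$. Inequality \eqref{eq:RH} holds in every bounded Lipschitz domain if and only if
\begin{equation}\label{eq:range}
\tau>0\qquad\text{and}\qquad\tau\ge(p-2)\theta .
\end{equation}
More precisely:
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $\eta>0$, depending only on $n,s,\Lambda$ and the Lipschitz character, such that \eqref{eq:RH} holds whenever $\tau>(p-2)_+(\theta-\eta)$. The constant depends also on $p,\beta$ and $\delta(x_0)$.
\item If $\tau\le0$, then $d\omega^{x_0}/d\sigma_\beta\notin L^p(\sigma_\beta)$ in every bounded Lipschitz domain.
\item If $0<\tau<(p-2)\theta$, then $d\omega^{x_0}/d\sigma_\beta\notin L^p(\sigma_\beta)$ in some bounded Lipschitz domain.
\end{enumerate}
For $\beta=s$, the range \eqref{eq:range} is $p\le 1+1/s$ if $n\ge3$ or $s\le1/2$, and $p\le4-2s$ if $n=2$ and $s>1/2$.
\end{thm}

As in \cite{CFR}, for $y\in\Omega^c$ let $u^*(y)$ be the supremum of $|u|$ over $\{x\in\Omega:\delta(x)\ge|x-y|/2\}$, or zero if this set is empty.

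\begin{thm}[Optimal $L^q$-solvability]\label{thm:Dir}
Let $q\in(1,\infty)$ and $\beta<1$ satisfy
\begin{equation}\label{eq:qrange}
q>\frac{1-\beta}{1-s}\qquad\text{and}\qquad q\ge\frac{1-\beta+2\theta}{1-s+\theta}.
\end{equation}
Let $\Omega$ be a bounded Lipschitz domain and $g\in L^q(\sigma_\beta)$. Then the Poisson integral of $g$ is the only distributional solution of $\LL u=0$ in $\Omega$, $u=g$ in $\Omega^c$, with $u^*\in L^q(\sigma_\beta)$, and $\|u^*\|_{L^q(\sigma_\beta)}\le C\|g\|_{L^q(\sigma_\beta)}$. If \eqref{eq:qrange} fails, there are a bounded Lipschitz domain and $0\le g\in L^q(\sigma_\beta)$ whose Poisson integral is identically $+\infty$.
\end{thm}

For $\beta=s$ the range is $q\ge1+s$, except when $n=2$ and $s>1/2$, where it is $q\ge(4-2s)/(3-2s)$.

The work closest to Theorems \ref{thm:RH} and \ref{thm:Dir} is that of Ma and Yang \cite{MY} on optimal $W^{t,p}$ estimates for the Poisson problem for $(-\Delta)^s$. They combine the square estimate of \cite{CFR} with pointwise boundary decay to get an interior, unweighted reverse-H\"older inequality for $u/\delta^s$. They prove optimality with Cantor sets and, in the plane, with sectors. For $(-\Delta)^s$, parts (a) and (c) of Theorem \ref{thm:RH} are exterior weighted counterparts of their results, and we use the same interpolation and the same kinds of examples. Part (b) relies on the lower bounds in Theorem \ref{thm:boundary}.

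We now leave the Lipschitz class. We call $\partial\Omega$ \emph{Ahlfors regular} if $\sigma(\Delta_r(\xi))\approx r^{n-1}$ for $\xi\in\partial\Omega$ and $r<\diam\Omega$. The set $\Omega$ has \emph{two-sided corkscrews} if, for some $c>0$ and all such $\xi,r$, both $B_r(\xi)\cap\Omega$ and $B_r(\xi)\setminus\overline\Omega$ contain a ball of radius $cr$.

\begin{thm}[Geometric characterization]\label{thm:geom}
Let $\Omega$ be a bounded open set with Ahlfors regular boundary. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Omega$ has two-sided corkscrews.
\item There are $\eta,r_0,C>0$ such that, for $x_0\in\Omega$, $\xi\in\partial\Omega$, $r<r_0$ with $|x_0-\xi|\ge10r$, and both signs,
\[
\fint_{\Delta_r(\xi)}\sup_{0<t\le r}\Big(\frac{k^{x_0}(\zeta,t)}{k^{x_0}(\xi,r)}\Big)^{\pm\eta}d\sigma(\zeta)\le C.
\]
\item There are $x_0\in\Omega$ and $r_0,C>0$ such that, for $\xi\in\partial\Omega$ and $0<t<r<r_0$,
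\[
\fint_{\Delta_r(\xi)}\Big|\log\frac{k^{x_0}(\zeta,t)}{k^{x_0}(\xi,r)}\Big|\,d\sigma(\zeta)\le C.
\]
\end{enumerate}
In that case the limits \eqref{eq:limits} exist and lie in $(0,\infty)$ almost everywhere, and $\log\dn G^{x_0}\in{\rm BMO}(\partial\Omega)$.
\end{thm}

This applies to all bounded chord-arc domains. The answer differs from the local one in \cite{AHMMT}, where a quantitative connectivity condition is necessary and exterior corkscrews are not. We know of no earlier results on questions (i) and (iii). In this larger class we can also determine the range of \eqref{eq:RH} for the natural weight.

\begin{thm}\label{thm:rough}
Let $p\in(1,\infty)$ and $\beta=s$. Inequality \eqref{eq:RH} holds in every bounded open set with Ahlfors regular boundary and two-sided corkscrews if and only if $p\le(1-s)/s$. In particular, the case $p=2$ extends to this class exactly when $s\le1/3$.
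\end{thm}

\begin{rmk}
The constants in \cite{CFR} are stable as $s\to1^-$. Here $s$ is fixed, and we make no such claim.
\end{rmk}

\subsection{Ideas of the proof}

Let $u$ be a positive solution above a Lipschitz graph that vanishes below it, and let $P=-\LL u$. We consider the measures $t^{-1}u(x+te_n)P(x)\,dx$, which live in a strip of height $t$ under the graph. Their integral against a test function $\psi$ is exactly the commutator of $\LL$ and $\psi$, evaluated on $u$ and a difference quotient of $u$. This gives a limit measure $\mu$, which plays the role of the boundary term in the Pohozaev identity \cite{RS14}. Translations of this kind go back to \cite{Sav}, and to \cite{BN} in the nonlocal setting.

The main step is to show that, when tested against smooth functions, $\mu$ differs from a multiple of Lebesgue measure by at most a constant times a weighted sum $\eps$ of $\beta$-numbers of the graph. The first power of $\eps$ is essential, since it is $\eps^2$ that satisfies a Carleson condition \cite{Dor}. The distance from $u$ to a half-space solution is only of order $\eps^{1/2}$ in energy, but it is of order $\eps$ in $L^1$. We expand the commutator around the half-space solution, and use the first bound for the quadratic term and the second for the linear term. A square function argument of the type introduced by Fefferman, Kenig and Pipher \cite{FKP} then gives $\mu\in A_\infty$.

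For Theorem \ref{thm:geom} we use the big pieces of Lipschitz domains of David and Jerison \cite{DJ} on both sides of the boundary. Interior pieces bound $k^{x_0}$ from below, and exterior pieces bound it from above. For the converse, we show that decay of order exactly $s$ is impossible where either side is thin.

\subsection{An application}

The following result upgrades \cite[Corollary 1.5]{CFR}, which bounds $u/\delta^s$ in $L^2$ on level sets, to a trace theorem with a larger exponent. We write $\|u\|_*=\int|u(y)|(1+|y|)^{-n-2s}dy$.

\begin{cor}\label{cor:trace}
Let $\Omega$ be an $L$-Lipschitz epigraph with $0\in\partial\Omega$. Let $u\in C(B_1)$ satisfy $\|u\|_*<\infty$, $\LL u=0$ in $B_1\cap\Omega$ and $u=0$ in $B_1\setminus\Omega$. Then $u/\delta^s$ has a non-tangential limit $\dn u$ a.e.\ on $\Delta_{1/2}(0)$, and $\|\dn u\|_{L^{2+\eta}(\Delta_{1/2}(0))}\le C\|u\|_*$, where $\eta,C>0$ depend only on $n,s,\Lambda,L$.
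\end{cor}

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the basic estimates. Section \ref{sec:boundary} proves the positive part of Theorem \ref{thm:boundary} and Corollary \ref{cor:trace}. Section \ref{sec:exp} contains the counterexamples and the proofs of Theorems \ref{thm:RH}, \ref{thm:Dir} and \ref{thm:rough}. Theorem \ref{thm:geom} is proved in Section \ref{sec:geom}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some basic notation}

We write $d=n-1$ and $x=(x',x_n)$, and $B'_r(a)$ denotes a ball of $\R^d$. Implicit constants depend on $n,s,\Lambda$ and on the geometric constants of the set under consideration. For a function $u$ we put
\[
k_u(x,r)=r^s\int_{\R^n}\frac{|u(y)|}{(r+|x-y|)^{n+2s}}\,dy .
\]
Thus $\|u\|_*=k_u(0,1)$, and $k_u(x,r)=\|r^{-s}u(x+r\,\cdot)\|_*$. We will use constantly that
\begin{equation}\label{eq:slow}
\begin{gathered}
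k_u(x,r)\approx k_u(y,\rho)\quad\text{if $\rho\approx r$ and $|x-y|\lesssim r$},\\
\int_{B_r(x)^c}\frac{|u(y)|}{|x-y|^{n+2s}}\,dy\lesssim r^{-s}k_u(x,r).
\end{gathered}
\end{equation}
Equations are meant in the sense of distributions, for functions with $\|u\|_*<\infty$. We say that $u$ is \emph{harmonic} where $\LL u=0$ and a \emph{subsolution} where $\LL u\le0$. The energy form is
\[
\EE(f,g)=\frac12\iint(f(x)-f(y))(g(x)-g(y))K(x-y)\,dx\,dy .
\]

The following facts are standard \cite{FR,BS}. The comparison principle and interior $C^s$ estimates hold. The positive part and the modulus of a harmonic function are subsolutions, and so is a continuous nonnegative function that is a subsolution where it is positive. The fundamental solution $\Phi$ is even, homogeneous and comparable to $|x|^{2s-n}$. For a bounded open set $D$, the Green function $G_D^x$ vanishes a.e.\ outside $D$, and $\LL G_D^x$ is the Dirac mass at $x$ minus $\omega_D^x$. The \emph{solution in $D$ with datum $g$} is $x\mapsto\int g\,d\omega_D^x$, extended by $g$. Finally, $(x\cdot\nu)_+^s$ is harmonic in $\{x\cdot\nu>0\}$.

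\subsection{Nonnegative solutions near the boundary}

Let $\Omega$ be open, with $|\partial\Omega|=0$. We call $u$ \emph{admissible} in a ball $B$ if
\begin{itemize}
\item $u\ge0$ in $\R^n$, $0<\|u\|_*<\infty$, and $u=0$ a.e.\ in $B\setminus\Omega$;
\item $\LL u=-\omega_u$ in $B$, for a nonnegative measure $\omega_u$ carried by $\Omega^c$.
\end{itemize}
A nontrivial nonnegative function that is continuous in $B$, harmonic in $B\cap\Omega$ and zero in $B\setminus\Omega$ is admissible. So is $G^{x_0}$ if $x_0\notin B$, with $\omega_u=\omega^{x_0}$.

We rely on three known results. The first consists of the two halves of the Harnack inequality; see \cite[Section 3.3]{FR} or \cite[Section 2]{RS19}. It passes to distributional sub- and supersolutions by mollification.

\begin{thm}\label{thm:harnack}
Let $u\ge0$ in $\R^n$ and $\kappa\in(0,1)$. If $\LL u\le0$ in $B_r(x)$, then $u\le C_\kappa r^sk_u(x,r)$ a.e.\ in $B_{\kappa r}(x)$. If $\LL u\ge0$ in $B_r(x)$, then $u\ge c_\kappa r^sk_u(x,r)$ a.e.\ in $B_{\kappa r}(x)$.
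\end{thm}

\begin{thm}[Boundary Harnack principle \cite{Bog,RS19}]\label{thm:BHP}
Let $\xi\in\partial\Omega$, and suppose that $\Omega$ coincides with a Lipschitz epigraph in $B_{2r}(\xi)$. If $u_1,u_2$ are admissible in $B_{2r}(\xi)$, then $u_1/u_2$ extends continuously to the closure of $\Omega\cap B_r(\xi)$, and is comparable there to $k_{u_1}(\xi,r)/k_{u_2}(\xi,r)$.
\end{thm}

The third is \cite[Theorem 1.2]{RS17} for a half-space. We apply that theorem to $f\one_{B_{3/2}}$, which is bounded by $C\|f\|_*$ because $|f|$ is a subsolution.

\begin{thm}\label{thm:flat}
Let $\gamma\in(0,s)$, $|\nu|=1$ and $H=\{x\cdot\nu>0\}$. Let $f\in C(B_2)$ be harmonic in $B_2\cap H$ and zero in $B_2\setminus H$. There is $c$ with $|c|\le C_\gamma\|f\|_*$ and $|f(x)-c(x\cdot\nu)_+^s|\le C_\gamma\|f\|_*|x|^{s+\gamma}$ in $B_{1/2}$.
\end{thm}

The next lemma is well known in Lipschitz domains \cite{Bog,CFR}. We include a proof because we need it for more general sets.

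\begin{lem}\label{lem:basic}
Let $\xi\in\partial\Omega$, let $u$ be admissible in $B_{4r}(\xi)$, and write $k=k_u$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u\lesssim r^sk(\xi,r)$ in $B_{3r}(\xi)$, and $\omega_u(B_r(\xi))\lesssim r^{n-s}k(\xi,r)$.
\item $u(x)\approx\delta(x)^sk(x,\delta(x))$ in $B_{2r}(\xi)\cap\Omega$. In $B_{2r}(\xi)\setminus\overline\Omega$ the measure $\omega_u$ has the density
\[
P_u(y)=\int u(z)K(y-z)\,dz\approx\delta(y)^{-s}k(y,\delta(y)).
\]
\item If $\Omega$ has two-sided corkscrews, then $u$ is continuous in $B_{4r}(\xi)$, $\omega_u$ does not charge $\partial\Omega$, and $\omega_u(B_r(\xi))\approx r^{n-s}k(\xi,r)$. Moreover, for some $\alpha\in(0,s)$,
\begin{equation}\label{eq:growth}
(t/r)^{s-\alpha}\lesssim\frac{k(\xi,t)}{k(\xi,r)}\lesssim(r/t)^{s-\alpha}\qquad\forall t\in(0,r].
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The bounds for $u$ in (a) and (b) follow from Theorem \ref{thm:harnack}. Testing the equation with a cutoff gives the bound for $\omega_u$. The estimate for $P_u$ holds because $u$ vanishes in $B_{\delta(y)}(y)$.

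We prove (c). By (a) and (b), $\omega_u(B_r(\xi))$ is comparable to the mass of an exterior corkscrew ball, and hence to $r^{n-s}k(\xi,r)$. Covering a compact subset of $\partial\Omega\cap B_{4r}(\xi)$ by balls of radius $t$, we bound its mass by $C$ times the mass of a fixed compact neighborhood intersected with $\{0<\delta<t\}$. This tends to zero with $t$.

Let $a_j=(2^jt)^{-s}k(\xi,2^jt)$ for $2^jt\le r$. Integrating $u$ over the concentric halves of the interior corkscrew balls at these scales, which have bounded overlap, gives $\sum_{j\ge i}a_j\le Ca_i$. So $a_j\lesssim2^{-\alpha j}a_0$, which is the first inequality in \eqref{eq:growth}.

For the second, let $h_t$ be the solution in $B_t(\xi)$ with datum $u$. Then $u\le h_{t'}\le h_t$ for $t'<t$. By (a), \eqref{eq:slow} and Theorem \ref{thm:harnack}, $h_t\approx t^sk(\xi,t)$ in $B_{t/2}(\xi)$. For a small fixed $c$, the function $h_t-h_{ct}\ge0$ is harmonic in $B_{ct}(\xi)$, and it equals $h_t$ on an exterior ball of radius comparable to $t$ inside $B_{t/2}(\xi)\setminus B_{ct}(\xi)$. Theorem \ref{thm:harnack} gives $h_{ct}(\xi)\le(1-c')h_t(\xi)$, and we iterate. Together with (a), this also shows that $u$ vanishes continuously on the boundary.
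\end{proof}

\section{Dahlberg's theorem on the boundary}\label{sec:boundary}

Until Theorem \ref{thm:local}, $\Omega=\{x_n>\phi(x')\}$, where $\phi:\R^d\to\R$ is $L$-Lipschitz. We write $\xi_a=(a,\phi(a))$, $f_t=f(\cdot+te_n)$ and $D_tf=(f_t-f)/t$.

We work with a function $u$ that is admissible in every ball and nondecreasing in $x_n$. To construct it, put $T_j=\phi(0)+2(1+L)j$. Let $u_j$ be the solution in $\{|x'|<j,\ \phi(x')<x_n<T_j\}$ whose datum is the indicator of $\{|x'|<j,\ x_n\ge T_j\}$. Comparison with vertical translates shows that $u_j$ is nondecreasing in $x_n$. Normalize it by $k_{u_j}(\xi_0,1)=1$. By \eqref{eq:growth}, $k_{u_j}(\xi_0,R)\lesssim R^{s-\alpha}$ for $1\le R\le j/4$. Hence the $u_j$ are locally equicontinuous and have uniformly small tails, and a subsequence converges to the desired $u$.

Write $P=P_u$, extended by zero, and $k(a,t)=k_u(\xi_a,t)$. By Lemma \ref{lem:basic}, $\LL u=-P$ in $\R^n$ and
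\begin{equation}\label{eq:vertical}
u(\xi_a+te_n)\approx t^sk(a,t),\qquad P(\xi_a-te_n)\approx t^{-s}k(a,t).
\end{equation}

\subsection{A quadratic measure on the graph}

Let $X=\{f\in H^s_{\rm loc}(\R^n):\|f\|_*<\infty\}$, and fix a large $M=M(n,L)$. For $\psi\in C_c^\infty(B_M)$ and $f,g\in X$, define the antisymmetric form
\[
\BB_\psi(f,g)=\EE(g,\psi f)-\EE(f,\psi g).
\]
Fix cutoffs $\chi_0\in C_c^\infty(B_{3M})$ and $\chi\in C_c^\infty(B_{5M})$ with $\chi_0=1$ on $B_{2M}$ and $\chi=1$ on $B_{4M}$.

\begin{lem}\label{lem:comm}
For $f\in X$ and $0<t<1$,
\begin{equation}\label{eq:comm}
|\BB_\psi(f,D_tf)|\le C_\psi\big(\|\chi f\|_{H^s}^2+\|f\|_*\|D_tf\|_*\big).
\end{equation}
If $f$ is also locally bounded, then
\begin{equation}\label{eq:cacc}
\|\chi f\|_{H^s}^2\lesssim\EE(f,\chi^2f)_++\|f\|_*\big(\|f\|_{L^\infty(B_{6M})}+\|f\|_*\big).
\end{equation}
\end{lem}

\begin{proof}
The symbol of $\LL$ is $m(z)=c_s\int_{\mathbb S^{n-1}}|z\cdot e|^{2s}K(e)\,de$, so $|\nabla m(z)|\lesssim|z|^{2s-1}$. Write $\langle z\rangle=1+|z|$. Then
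\[
|m(z)-m(w)|\lesssim\langle z-w\rangle^3\langle z\rangle^s\langle w\rangle^{s-1}.
\]
Indeed, if $|w|\ge1$ and $|z-w|\le|w|/2$ we use the gradient bound, and otherwise $\langle z\rangle+\langle w\rangle\lesssim\langle z-w\rangle$. For compactly supported $f,g$,
\[
\BB_\psi(f,g)=c_n\iint(m(w)-m(z))\,\hat\psi(w-z)\hat f(z)\overline{\hat g(w)}\,dz\,dw,
\]
so Young's inequality gives $|\BB_\psi(f,g)|\le C_\psi\|f\|_{H^s}\|g\|_{H^{s-1}}$. In general we split $f$ and $g$ with $\chi_0$. In each term containing $1-\chi_0$ the two arguments of $\EE$ have separated supports, so the term is at most $C_\psi\|f\|_*\|g\|_*$. Since $\|\chi_0D_tf\|_{H^{s-1}}\lesssim\|\chi f\|_{H^s}$, we get \eqref{eq:comm}. Inequality \eqref{eq:cacc} follows from the identity
\[
\EE(\chi f,\chi f)=\EE(f,\chi^2f)+\frac12\iint(\chi(x)-\chi(y))^2f(x)f(y)K(x-y)\,dx\,dy.\qedhere
\]
\end{proof}

The mollifications of $u$ are nonnegative subsolutions. Applying \eqref{eq:cacc} to them shows that $u\in X$ and $\|\chi u\|_{H^s}\lesssim\|u\|_*$. Mollification also gives $\EE(u,\zeta)=-\int P\zeta$ for continuous, compactly supported $\zeta\in H^s$. Since $D_tu\ge0$, moving the difference quotient onto the weight gives $\|D_tu\|_*\lesssim\|u\|_*$ for $0<t<1$.

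Define, for $a\in\R^d$,
\[
\mu_t(a)=\frac1t\int_\R u(a,x_n+t)P(a,x_n)\,dx_n .
\]
The integrand vanishes unless $\phi(a)-t<x_n<\phi(a)$, and \eqref{eq:vertical} gives $\mu_t(a)\gtrsim k(a,t)^2$. Suppose that $\phi(0)=0$. Given $\varphi\in C_c^\infty(B'_1)$, let $\psi\in C_c^\infty(B_{M-1})$ be the product of $\varphi(x')$ and a fixed function of $x_n$ equal to $1$ on $[-M/2,M/2]$. We have $uP_t=0$ and $\BB_\psi(u,u)=0$. Therefore
\begin{equation}\label{eq:identity}
\int\varphi\,\mu_t\,da=\frac1t\int\psi\,(u_tP-uP_t)\,dx=\BB_\psi(u,D_tu)\qquad\forall t\in(0,1).
\end{equation}
By \eqref{eq:comm}, this is at most $C_\varphi k(0,1)^2$. After translating and rescaling we obtain
\begin{equation}\label{eq:square}
\fint_{B'_r(a)}k(a',t)^2\,da'\lesssim\fint_{B'_r(a)}\mu_t(a')\,da'\lesssim k(a,r)^2\qquad\text{for }0<t\lesssim r .
\end{equation}
We fix a sequence $t_j\to0$ along which $\mu_{t_j}\,da$ converges weakly to a Radon measure $\mu$ on $\R^d$. It satisfies $\mu(B'_r(a))\lesssim r^dk(a,r)^2$.

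\subsection{Approximation by half-space solutions}

Let $q_*=2+1/n$, and define
\[
\beta_\phi(a,r)=\min_{\ell\text{ affine}}\frac1r\left(\fint_{B'_r(a)}|\phi-\ell|^{q_*}\right)^{1/q_*}\le L,\qquad\eps(a,r)=\sum_{j\ge0}2^{-j\alpha/3}\beta_\phi(a,2^jr).
\]
The minimizer $\ell$ satisfies $|\nabla\ell|+r^{-1}|\ell(a)-\phi(a)|\lesssim1$. Since $(d-2)q_*<2d$, Dorronsoro's theorem \cite{Dor} gives $\int_0^r\fint_{B'_r(a)}\beta_\phi(a',t)^2\,da'\,dt/t\lesssim1$. With $\beta_\phi(a',2^jt)$ in place of $\beta_\phi(a',t)$ the bound becomes $C(1+j)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:carleson}
\int_0^r\fint_{B'_r(a)}\eps(a',t)^2\,da'\,\frac{dt}t\lesssim1 .
\end{equation}

For an affine function $\ell$ with $|\nabla\ell|\lesssim1$, let $v=(x_n-\ell(x'))_+^s$ and $H=\{v>0\}$. Then $\LL v=-P_v$, where $P_v$ is a constant multiple of $(\ell(x')-x_n)^{-s}\one_{H^c}$. The function $\mu_t$ built from $v$ is the constant
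\[
\kappa_\ell=\int_0^1(1-t)^st^{-s}\,dt\int_{\R^n}(z_n-\nabla\ell\cdot z'-1)_+^sK(z)\,dz\approx1,
\]
which depends continuously on $\nabla\ell$. The next lemma will control the linear term in the expansion of \eqref{eq:identity} around $v$.

\begin{lem}\label{lem:linear}
Let $|\ell(0)|+|\nabla\ell|\lesssim1$, let $f\in X$ be locally bounded, and let $\psi\in C_c^\infty(B_M)$. Then, as $t\to0$ from either side,
\[
|\BB_\psi(f,D_tv)|\lesssim\|\psi\|_{C^2}\left(\|f\|_*+\int_{B_{2M}}|f|P_v+o(1)\right),
\]
where $o(1)$ does not depend on $\psi$.
\end{lem}

\begin{proof}
Let $\|\psi\|_{C^2}=1$. Rotate coordinates so that $v$ depends only on $x_n$; the class \eqref{eq:L} is unchanged. The difference quotient is then a bounded multiple of $v'*\rho_t$, where $\rho_t$ is a probability density supported in $[-|t|,|t|]$. Since $P_v*\rho_t\to P_v$ in $L^1_{\rm loc}$, by mollifying $\rho_t$ it suffices to show that
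\[
|\BB_\psi(f,g)|\lesssim\|f\|_*+\int_{B_{2M}}|f|\,(P_v*\rho),\qquad g=v'*\rho,
\]
for every smooth probability density $\rho$ supported in $[-1,1]$. We have $\BB_\psi(f,g)=\int fF$, with
\[
F(x)=\psi\LL g-\LL(\psi g)={\rm P.V.}\int(\psi(x+z)-\psi(x))\,g(x_n+z_n)K(z)\,dz .
\]
Outside $B_{2M}$ we have $|F(x)|\lesssim|x|^{-n-2s}$. Inside, fix $\varsigma\in(s,\min\{1,2s\})$ and write
\[
\psi(x+z)-\psi(x)=\nabla\psi(x)\cdot z+O(\min\{|z|,|z|^{1+\varsigma}\}).
\]
After integration in $z'$, the error contributes at most
\[
C\int_\R\min\{|z_n|^{-2s},|z_n|^{\varsigma-2s}\}\,|g(x_n+z_n)|\,dz_n\lesssim1,
\]
because $v'$ is a bounded multiple of a translate of $(x_n)_+^{s-1}$, and $\varsigma>s$. For the main term put $\mathbf b=\int_{\R^d}(z',1)K(z',1)\,dz'$, so that $|\mathbf b|\approx\mathbf b_n\approx1$. Integrating in $z'$ and then by parts,
\begin{align*}
{\rm P.V.}\int z\,g(x_n+z_n)K(z)\,dz&=\mathbf b\int_0^\infty\frac{g(x_n+y)-g(x_n-y)}{y^{2s}}\,dy\\
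&=-\frac{2s\,\mathbf b}{\mathbf b_n}\,\LL(v*\rho)=\frac{2s\,\mathbf b}{\mathbf b_n}\,P_v*\rho .
\end{align*}
Thus $|F|\lesssim1+P_v*\rho$ in $B_{2M}$, as required.
\end{proof}

The following proposition is the core of the paper.

\begin{prop}\label{prop:key}
Let $a\in\R^d$ and $r>0$. Let $\ell$ be the minimizer in $\beta_\phi(a,r)$, and $v=(x_n-\ell(x'))_+^s$. There is a number $c$ with $0\le c\lesssim k(a,r)$ such that
\begin{equation}\label{eq:L1}
k_{u-cv}(\xi_a,r)\lesssim\eps(a,r)\,k(a,r)
\end{equation}
and, for all $\varphi\in C_c^\infty(B'_1)$,
\begin{equation}\label{eq:weak}
\left|\frac1{r^d}\int\varphi\Big(\frac{a'-a}r\Big)d\mu(a')-\kappa_\ell c^2\int\varphi\right|\le C_\varphi\,\eps(a,r)\,k(a,r)^2 .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\xi_a=0$, $r=1$ and $k(0,1)=1$. Write $\eps=\eps(0,1)\lesssim1$. Everything will be controlled by the measure
\[
d\lambda=(uP_v+vP)\,dx,
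\]
which lives between the graphs of $\phi$ and $\ell$.

\smallskip\noindent\textbf{Step 1:} We show that, for $R=2^j\ge1$,
\begin{equation}\label{eq:lambda}
\lambda(\{|x'|<R\})\lesssim R^{n+s-\alpha}\sum_{i=0}^j\beta_\phi(0,2^i).
\end{equation}
Let $h=|\phi-\ell|$, which is at most $CR$ on $B'_R$, and let $h_R=(\fint_{B'_R}h^{q_*})^{1/q_*}$. Comparing the minimizers at consecutive dyadic scales gives $h_R\lesssim R\sum_{i\le j}\beta_\phi(0,2^i)$.

Consider the vertical line over a point $a'$. If $\phi(a')<\ell(a')$, only $uP_v$ contributes, and its integral is at most $Ch\,k(a',h)$ by monotonicity and \eqref{eq:vertical}. If $\phi(a')>\ell(a')$, only $vP$ contributes, and $v\le h^s$ there. In both cases the integral over the line is at most $Ch^s\int_0^ht^{-s}k(a',t)\,dt$. By Fubini, Cauchy--Schwarz and \eqref{eq:square},
\begin{align*}
R^{-d}\lambda(\{|x'|<R\})&\lesssim k(0,R)\int_0^{CR}t^{-s}\left(\fint_{B'_R}h^{2s}\one_{\{h>t\}}\right)^{1/2}dt\\
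&\le k(0,R)\int_0^\infty t^{-s}\min\big\{h_R^s,\ t^{s-q_*/2}h_R^{q_*/2}\big\}\,dt\lesssim k(0,R)\,h_R ,
\end{align*}
where we used $q_*>2$. Since $k(0,R)\lesssim R^{s-\alpha}$, this proves \eqref{eq:lambda}. In particular $\lambda(B_{6M})\lesssim\eps$.

\smallskip\noindent\textbf{Step 2:} We prove \eqref{eq:L1}. Let $o=(0,\ell(0))\in\partial H$, $E(R)=\min_{c\in\R}k_{u-cv}(o,R)$ and $\gamma=s-\alpha/3$. We claim that
\begin{equation}\label{eq:camp}
E(\vartheta R)\le C\vartheta^\gamma E(R)+C_\vartheta R^{-n}\lambda(B_{4R}(o))\qquad\forall R>0,\ \vartheta\in(0,1/2).
\end{equation}
To prove it, take $o=0$ and $R=1$ by scaling. Let $f=u-cv$ attain $E(1)$, and let $D=H\cap B_2$. Let $f^0$ be the solution in $D$ whose datum is $0$ on $B_4\setminus H$ and $f$ elsewhere, and put $f^1=f-f^0$. Outside $D$ we have $f^1=u\one_{B_4\setminus H}$. Since $\LL f=-P$ in $D$, Green's formula for the mollifications of $f$ gives
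\[
f^1(x)=\int_{B_4\setminus H}u(y)\int_DG_D^x(z)K(y-z)\,dz\,dy-\int_DG_D^x(y)P(y)\,dy\qquad\text{for a.e. }x\in D.
\]
As $\LL(v\one_{B_4})\gtrsim1$ in $D$, comparison gives $\int_DG_D^x(z)\,dx\lesssim v(z)$. We integrate the last formula over $D$, and use $P_v\gtrsim1$ on $B_4\setminus H$ for the exterior part. This yields $\|f^1\|_{L^1(\R^n)}\lesssim\lambda(B_4)$, and hence $\|f^0\|_*\le E(1)+C\lambda(B_4)$. Theorem \ref{thm:flat} provides $c'$ with
\[
k_{f^0-c'v}(0,\vartheta)\lesssim(\vartheta^\gamma+\vartheta^s)\|f^0\|_* .
\]
Since $k_{f^1}(0,\vartheta)\le\vartheta^{-n-s}\|f^1\|_{L^1}$, the claim follows.

Fix $\vartheta$, a power of $2$, with $C\vartheta^\gamma\le\vartheta^{s-2\alpha/3}$. We iterate \eqref{eq:camp} from $R=\vartheta^{-N}$ down to $1$. The first term disappears as $N\to\infty$, because $E(R)\lesssim k(0,R)\lesssim R^{s-\alpha}$. With \eqref{eq:lambda} we obtain
\[
E(1)\lesssim\sum_{j\ge0}2^{-j\alpha/3}\sum_{i\le j}\beta_\phi(0,2^i)\lesssim\eps .
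\]
Since $u\ge0$, the minimum $E(1)$ is attained at some $c\ge0$, and $c\,k_v(o,1)\le2k_u(o,1)$ gives $c\lesssim1$. This proves \eqref{eq:L1}.

\smallskip\noindent\textbf{Step 3:} We prove \eqref{eq:weak}. Put $V=cv$ and $f=u-V$. Then $\|f\|_*\lesssim\eps$, $\|f\|_{L^\infty(B_{6M})}\lesssim1$ and $\|D_tf\|_*\lesssim1$. Since $uP=vP_v=0$,
\[
\EE(f,\chi^2f)=-\int\chi^2(P-cP_v)(u-cv)=c\int\chi^2\,d\lambda\lesssim\eps .
\]
Lemma \ref{lem:comm} now gives $|\BB_\psi(f,D_tf)|\le C_\varphi\eps$. Identity \eqref{eq:identity} holds for $V$ as well as for $u$, with the same $\psi$. Hence
\[
\int\varphi\,\mu_t-\kappa_\ell c^2\int\varphi=\BB_\psi(f,D_tf)+\BB_\psi(f,D_tV)+\BB_\psi(V,D_tf).
\]
By translation invariance and antisymmetry,
\[
\BB_\psi(V,D_tf)=\BB_{\psi_{-t}}(f,D_{-t}V)+\BB_{D_{-t}\psi}(f,V).
\]
The last term equals $\BB_{D_{-t}\psi}(u,V)=c\int(D_{-t}\psi)(vP-uP_v)$, so it is at most $C_\varphi\eps$ in absolute value. Finally $|f|P_v=uP_v$, so Lemma \ref{lem:linear} bounds $\BB_\psi(f,D_tV)$ and $\BB_{\psi_{-t}}(f,D_{-t}V)$ by $C_\varphi(\eps+o(1))$. We let $t\to0$ along the chosen sequence.
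\end{proof}

\subsection{The $A_\infty$ property and non-tangential limits}

\begin{prop}\label{prop:Ainfty}
We have $d\mu=W\,da$, and there is $\eta>0$ such that, for every ball $B'=B'_r(a)$,
\begin{equation}\label{eq:Ainfty}
\left(\fint_{B'}W^{1+\eta}\right)^{\frac1{1+\eta}}\approx\fint_{B'}W\approx\left(\fint_{B'}W^{-\eta}\right)^{-\frac1\eta}\approx k(a,r)^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\eps_0>0$ be small. By \eqref{eq:carleson}, there are $a_1\in B'_{r/2}(a)$ and $c(\eps_0)r<r_1<r/2$ with $\eps(a_1,r_1)\le\eps_0$. At this location and scale, \eqref{eq:L1} forces $c\gtrsim k(a_1,r_1)$. Then \eqref{eq:weak} gives $\mu(B'_{r_1}(a_1))\gtrsim r_1^dk(a_1,r_1)^2$. Together with \eqref{eq:slow} and \eqref{eq:square}, this shows that
\[
\mu(B'_r(a))\approx r^dk(a,r)^2 .
\]

Let $\varphi\in C_c^\infty(B'_1)$ be an even probability density that is positive on $\overline{B'_{1/2}}$. Write $\varphi^{(t)}=t^{-d}\varphi(\cdot/t)$, and set
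\[
W^{(t)}=\varphi^{(t)}*\mu\approx k(\cdot,t)^2,\qquad Z^{(t)}=(y\varphi(y))^{(t)}*\mu .
\]
The functions $\nabla\varphi$ and $y\varphi(y)$ have mean zero. By \eqref{eq:weak},
\[
t|\nabla W^{(t)}|+|Z^{(t)}|\lesssim\eps(\cdot,t)\,W^{(t)} .
\]
Moreover $\partial_tW^{(t)}=-\dive Z^{(t)}$, so that
\[
\partial_t\log W^{(t)}=-\dive\frac{Z^{(t)}}{W^{(t)}}-\frac{Z^{(t)}\cdot\nabla W^{(t)}}{(W^{(t)})^2}.
\]
Integrating against $\varphi^{(r)}(\cdot-a)$, we find
\[
\left|\frac d{dt}\int\varphi^{(r)}(a'-a)\log W^{(t)}(a')\,da'\right|\lesssim\frac1r+\frac1t\fint_{B'_r(a)}\eps(a',t)^2\,da' .
\]
By \eqref{eq:carleson}, the right-hand side has bounded integral over $(0,r)$. Let $w=W^{(t)}/k(a,r)^2$, with $t\le r$. We conclude that $\int\varphi^{(r)}(\cdot-a)\log w\ge-C$. Since also $\fint_{B'_r(a)}w\lesssim1$, it follows that $\fint_{B'_{r/2}(a)}|\log w|\lesssim1$. Therefore
\[
\fint_{B'}W^{(t)}\lesssim\exp\fint_{B'}\log W^{(t)}
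\]
for all $t$ and all balls $B'$; for balls of radius at most $t$ this follows from \eqref{eq:slow}.

This is the $A_\infty$ condition, uniformly in $t$. It implies uniform reverse-H\"older and $A_p$ inequalities \cite[Section 7.3]{Gra}, that is, \eqref{eq:Ainfty} for $W^{(t)}$ with $t\le r$. In particular $W^{(t)}$ is bounded in $L^{1+\eta}_{\rm loc}$. So $d\mu=W\,da$ and $W^{(t)}\to W$ a.e. Fatou's lemma and Jensen's inequality give \eqref{eq:Ainfty}.
\end{proof}

We now pass to arbitrary admissible functions.

\begin{thm}\label{thm:local}
Let $\xi\in\partial\Omega$, and suppose that in $B_{10r}(\xi)$ the set $\Omega$ coincides with a rotated $L$-Lipschitz epigraph. Let $w$ be admissible in $B_{10r}(\xi)$, with $k_w(\xi,r)=1$. There is $\eta=\eta(n,s,\Lambda,L)\in(0,\theta)$ such that
\begin{gather}
\fint_{\Delta_r(\xi)}\Big(\sup_{t\le r}k_w(\zeta,t)^{2+\eta}+\sup_{t\le r}k_w(\zeta,t)^{-\eta}\Big)\,d\sigma(\zeta)\lesssim1,\label{eq:max}\\
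k_w(\zeta,t)\lesssim(r/t)^{\theta-\eta}\qquad\forall\zeta\in\Delta_r(\xi),\ t\le r.\label{eq:point}
\end{gather}
At a.e.\ $\zeta\in\Delta_r(\xi)$, the functions $w/\delta^s$ and $\delta^sP_w$ have non-tangential limits $\dn w(\zeta)$ and $b(\nu)\dn w(\zeta)$, and $\dn w(\zeta)\approx k_w(\zeta,t)$ for all sufficiently small $t$.
\end{thm}

\begin{proof}
Let $u$ be the function constructed above for the epigraph, with $k_u(\xi,r)=1$. By Theorem \ref{thm:BHP} and Lemma \ref{lem:basic}(b), $k_w(\zeta,t)\approx k_u(\zeta,t)$ for $\zeta\in\Delta_r(\xi)$ and $t\le r$. So it suffices to prove \eqref{eq:max} and \eqref{eq:point} for $u$.

Let $\eta_0$ be the exponent in \eqref{eq:Ainfty}. We have $k(a,t)^2\approx\fint_{B'_t(a)}W$, and so $k(a,t)^{-\eta_0}\lesssim\fint_{B'_t(a)}W^{-\eta_0/2}$ by Jensen's inequality. The Hardy--Littlewood theorem in $L^{1+\eta_0}$ and in $L^2$ gives \eqref{eq:max}. By H\"older's inequality, $t^dk(a,t)^2\lesssim(t/r)^{d\eta_0/(1+\eta_0)}r^d$. This and \eqref{eq:growth} give \eqref{eq:point}.

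Let $a$ be a point of differentiability of $\phi$ and a Lebesgue point of $W$, with $0<W(a)<\infty$. Put $\zeta=\xi_a$. As $t\to0$ we have $k(a,t)\approx W(a)^{1/2}$ and $\eps(a,t)\to0$. The minimizers $\ell_t$ satisfy $|\nabla\ell_t-\nabla\phi(a)|+t^{-1}|\ell_t(a)-\phi(a)|\to0$. By \eqref{eq:weak}, the corresponding constants satisfy $\kappa_{\ell_t}c_t^2\to W(a)$, so $c_t$ converges. Then \eqref{eq:L1} shows that $t^{-s}u(\zeta+t\,\cdot)$ converges in $\|\cdot\|_*$ to a multiple of $(x\cdot\nu)_+^s$, where $\nu$ is the inner normal. The multiple is comparable to $W(a)^{1/2}$.

The quotient $w/u$ is continuous at $\zeta$. The tails of $t^{-s}w(\zeta+t\,\cdot)$ are uniformly small as $t\to0$, by \eqref{eq:slow} and the boundedness of $k_w(\zeta,t)$. Hence
\begin{equation}\label{eq:blowup}
\big\|t^{-s}w(\zeta+t\,\cdot)-c\,(x\cdot\nu)_+^s\big\|_*\to0
\end{equation}
for some $c\approx W(a)^{1/2}$. Theorem \ref{thm:harnack}, applied to the modulus of the difference, makes the convergence locally uniform in $\{x\cdot\nu>0\}$. The formula for $P_w$ shows that $t^sP_w(\zeta+ty)\to c\,b(\nu)|y\cdot\nu|^{-s}$ locally uniformly in $\{y\cdot\nu<0\}$. Since $t^{-1}\delta(\zeta+tx)\to|x\cdot\nu|$, both limits exist, with $\dn w(\zeta)=c$.
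\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Apply Theorem \ref{thm:local} to a multiple of $G^{x_0}$. By \eqref{eq:max} and the monotonicity of power means, any function lying between constant multiples of $\inf_{t\le r}k^{x_0}(\cdot,t)$ and $\sup_{t\le r}k^{x_0}(\cdot,t)$ has all its means of order $p\in[-\eta,2+\eta]$ comparable to $k^{x_0}(\xi,r)$. With Lemma \ref{lem:basic}(c), this gives \eqref{eq:moments}. The last assertion is proved at the end of Section \ref{sec:examples}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trace}]
Since $|u|$ is a subsolution in $B_1$, it is at most $C\|u\|_*$ in $B_{7/8}$. Write $u=w_+-w_-$, where $w_\pm$ is the solution in $\Omega\cap B_{3/4}$ with datum $u_\pm$. Each $w_\pm$ is either zero or admissible in $B_{3/4}$, and $\|w_\pm\|_*\lesssim\|u\|_*$. Cover $\Delta_{1/2}(0)$ by small balls and apply Theorem \ref{thm:local}.
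\end{proof}

\section{Optimal exponents and the Dirichlet problem}\label{sec:exp}

In this section $k=k^{x_0}$, and constants may depend on $p$, $\beta$ and $\delta(x_0)$. We write
\[
I(A)=\int_A\Big(\frac{d\omega^{x_0}}{d\sigma_\beta}\Big)^pd\sigma_\beta .
\]
Suppose that $\Omega$ has Ahlfors regular boundary and two-sided corkscrews, and let $r_1>0$ be small. For $B=B_r(\xi)$ with $\xi\in\partial\Omega$ and $r\le r_1$, we have $\sigma_\beta(B)\approx r^{n-\beta}$, and Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:I}
I(B)\approx\int_{B\setminus\overline\Omega}\delta^{\tau-1}k(y,\delta(y))^p\,dy,\qquad\frac{\omega^{x_0}(B)^p}{\sigma_\beta(B)^{p-1}}\approx r^{d+\tau}k(\xi,r)^p .
\end{equation}
It is enough to prove \eqref{eq:RH} for these balls. Indeed, on $\{\delta\ge r_1/2\}$ we have $P^{x_0}\lesssim\delta^{-n-2s}$, so $d\omega^{x_0}/d\sigma_\beta$ is bounded there. A finite covering then gives $I(\R^n)\lesssim1$, while $\omega^{x_0}(B)\approx\sigma_\beta(B)\approx1$ for boundary balls of radius at least $r_1$.

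\subsection{Counterexamples}\label{sec:examples}

We begin with a barrier argument, taken from the proof of the boundary Harnack principle in \cite{RS19}. Its constant does not depend on $\Omega$.

\begin{lem}\label{lem:barrier}
Let $B_{1/2}(e_n)\subset\Omega$, and let $u\ge0$ be harmonic in $B_{1/2}(e_n)$ and in $B_{1/2}\cap\Omega$. Let $U\le(1+|x|)^s$ be upper semicontinuous, harmonic in $B_{1/2}\cap\Omega$, and nonpositive on $\overline{B_{1/2}}\setminus\Omega$. Then $u\ge c\,u(e_n)U$ in $B_{1/4}\cap\Omega$, with $c=c(n,s,\Lambda)>0$.
\end{lem}

\begin{proof}
Let $\chi_1\in C_c^\infty(B_{1/2})$ satisfy $0\le\chi_1\le1$ and $\chi_1=1$ on $B_{1/4}$. Put
\[
z=U_+\one_{B_1}+2(\chi_1-1)+C_1\one_{B_{1/4}(e_n)} .
\]
For $C_1=C_1(n,s,\Lambda)$ large, $\LL z\le0$ in $B_{1/2}\cap\Omega$. Outside this set $z\le C_1\one_{B_{1/4}(e_n)}$, and $u\gtrsim u(e_n)$ on $B_{1/4}(e_n)$. Comparison gives $u\gtrsim u(e_n)z$, and $z=U_+$ in $B_{1/4}$.
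\end{proof}

In the plane we need a solution in the complement of a half-line. For $(-\Delta)^s$ its degree is known; see \cite{Mic} and \cite[Section 2]{MY}.

\begin{lem}\label{lem:slit}
Let $n=2$, $s>1/2$ and $S=\{0\}\times(-\infty,0]$. There is a continuous function $U_0$, homogeneous of degree $s-1/2$, that is harmonic in $\R^2\setminus S$, vanishes on $S$, and satisfies $U_0(e_2)>0$.
\end{lem}

\begin{proof}
Let $\gamma=s-1/2$ and
\[
U_0(x)=\int_0^\infty\big(\Phi(ye_2)-\Phi(x+ye_2)\big)y^{-\gamma}\,dy .
\]
Since $\Phi$ is $C^s$ away from the origin, the integrand is $O(|x|^sy^{-3/2})$ for $y>2|x|$. For bounded $y$ it is uniformly integrable, because $\Phi(x+ye_2)\lesssim|x_2+y|^{2s-2}$ and $2s-2-\gamma>-1$. So $U_0$ is continuous and homogeneous of degree $\gamma$, and the integral of the modulus is $O(|x|^\gamma)$. By superposition, $U_0$ is harmonic off $S$. As $\Phi(ye_2)=\Phi(e_2)|y|^{2s-2}$, we have $U_0(e_2)>0$. Finally, the substitution $y\mapsto1/y$ on $(1,R)$ gives, as $R\to\infty$,
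\begin{align*}
\int_0^R|1-y|^{2s-2}y^{-\gamma}\,dy&=\int_{1/R}^1(1-y)^{2s-2}(1+y)y^{-\gamma-1}\,dy+o(1)\\
&=\Big[-\frac{(1-y)^{2\gamma}y^{-\gamma}}\gamma\Big]_{1/R}^1+o(1)=\frac{R^\gamma}\gamma+o(1).
\end{align*}
Since $\int_0^Ry^{2s-2-\gamma}dy=R^\gamma/\gamma$, we get $U_0(-e_2)=0$.
\end{proof}

Given $m\in[0,d)$, fix a compact set $E\subset B'_1$ carrying a measure $\mu_E$ with $\mu_E(B'_r(a))\approx r^m$ for $a\in E$ and $r\le3$. One can take a point if $m=0$, and a product of Cantor sets otherwise. For small $\eps>0$ we consider three examples, each with an exponent $\gamma$ and with pole $x_0=3e_n$.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item $2s\le d$, $m=d-2s$, $\gamma=0$, and $\Omega=\{|x'|<4,\ -\dist(x',E)/\eps<x_n<4\}$.
\item $n=2$, $s>1/2$, $E=\{0\}$, $m=0$, $\gamma=s-1/2$, and $\Omega$ is given by the same formula.
\item $m\in[0,d)$ is arbitrary, $\gamma=(2s-1)_+$, and $\Omega=B_8\setminus\{|x'|\le4,\ |x_n|\le\eps\dist(x',E)\}$.
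\end{enumerate}
Examples (I) and (II) are bounded Lipschitz domains. Together they cover all $n$ and $s$, and they satisfy $s-\gamma=\theta$ and $d-m=2\theta$. Example (III) has Ahlfors regular boundary. It has two-sided corkscrews because $E$ is porous, as $m<d$.

\begin{prop}\label{prop:examples}
Let $\kappa>0$. In each example, if $\eps$ is small enough, then $k(\xi,t)\gtrsim t^{\gamma+\kappa-s}$ for all $\xi\in E\times\{0\}$ and all small $t$.
\end{prop}

\begin{proof}
Fix such a $\xi$ and $r\le1$, and rescale so that $\xi=0$ and $r=1$; the measure $\mu_E$ is multiplied by $r^{-m}$. We will find $U$ as in Lemma \ref{lem:barrier} with
\begin{equation}\label{eq:U}
U(\rho e_n)\ge c\rho^\gamma-o(1)\qquad\text{as $\eps\to0$, for each fixed $\rho\in(0,1/4)$},
\end{equation}
uniformly in $\xi$ and $r$, where $c>0$ is independent of $\rho$.

In example (I), let $\mu_*$ be the product of $\mu_E$ restricted to $B'_3$ and Lebesgue measure on $[-3,0]$. In example (III) with $s\le1/2$, let $\mu_*$ be surface measure on $B'_3\times\{0\}$. In both cases $\mu_*$ is supported in $\Omega^c$, and every $x\in\overline{B_{1/2}}\setminus\Omega$ satisfies $\mu_*(B_t(x))\gtrsim t^{n-2s}$ for $2\eps\le t\le1$. Thus $\Phi*\mu_*(x)\gtrsim\log(1/\eps)$ at such points, and we take
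\[
U=1-\frac{C\,\Phi*\mu_*}{\log(1/\eps)}.
\]
In example (II) we take a fixed multiple of $U_0-\sup_{\overline{B_{1/2}}\setminus\Omega}U_0$; the supremum tends to zero with $\eps$. In example (III) with $s>1/2$ we take $U=|x_n|^{2s-1}-\eps^{2s-1}$. This is harmonic off $\{x_n=0\}$, since $|x_n|^{2s-1}$ is a multiple of the one-dimensional fundamental solution. In all cases \eqref{eq:U} holds.

By Lemma \ref{lem:barrier}, $G^{x_0}(\xi+\rho re_n)\ge c_1\rho^\gamma G^{x_0}(\xi+re_n)$ for $\eps\le\eps(\rho)$, with $c_1$ independent of $\rho$. Choose $\rho$ with $\rho^\kappa\le c_1$, then fix $\eps$ and iterate in $r$. Lemma \ref{lem:basic}(b) gives the result.
\end{proof}

For small $t$, the set $E$ contains at least $ct^{-m}$ points at mutual distances at least $2t$. Using the surface balls and the exterior corkscrew balls of size $t$ at these points, together with \eqref{eq:I}, we obtain
\begin{equation}\label{eq:lower}
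\int_{\partial\Omega}k(\zeta,t)^p\,d\sigma\gtrsim t^{d-m-p(s-\gamma-\kappa)},\qquad I(\R^n)\gtrsim t^{\tau+d-m-p(s-\gamma-\kappa)} .
\end{equation}
In examples (I) and (II) the first exponent is $-(p-2)\theta+p\kappa$, which is negative for $p>2$ and small $\kappa$. On the other hand, \eqref{eq:moments} with exponent $2$ and Jensen's inequality give $\int k(\cdot,t)^p\,d\sigma\lesssim\int(\dn G^{x_0})^p\,d\sigma$. So $\dn G^{x_0}\notin L^p(\sigma)$, and the proof of Theorem \ref{thm:boundary} is complete.

\subsection{Reverse-H\"older inequalities and $L^q$-solvability}

\begin{proof}[Proof of Theorem \ref{thm:RH}]
Let $r\le r_1$. We integrate the first formula in \eqref{eq:I} along vertical segments in a boundary chart, which gives
\[
J(cr)\lesssim I(B_r(\xi))\lesssim J(Cr),\qquad J(\rho)\coloneqq\int_0^\rho t^{\tau-1}\int_{\Delta_\rho(\xi)}k(\zeta,t)^p\,d\sigma(\zeta)\,dt .
\]
By \eqref{eq:max} and \eqref{eq:point}, for $t\le\rho$,
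\[
k(\xi,\rho)^p\lesssim\fint_{\Delta_\rho(\xi)}k(\zeta,t)^p\,d\sigma(\zeta)\lesssim(\rho/t)^{(p-2)_+(\theta-\eta)}k(\xi,\rho)^p .
\]
If $\tau>(p-2)_+(\theta-\eta)$, the upper bound gives $I(B_r(\xi))\lesssim r^{d+\tau}k(\xi,r)^p$. By \eqref{eq:I} this proves (a). If $\tau\le0$, the lower bound gives $I(B_r(\xi))=\infty$, which is (b). If $\tau<(p-2)\theta$, we use example (I) or (II) with $p\kappa<(p-2)\theta-\tau$ and let $t\to0$ in \eqref{eq:lower}. This proves (c). Finally, \eqref{eq:range} implies the condition in (a), and if \eqref{eq:range} fails then (b) or (c) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Dir}]
With $p=q/(q-1)$, conditions \eqref{eq:qrange} and \eqref{eq:range} are equivalent. Suppose they hold, and fix $x_0$ with $\delta(x_0)\approx1$. The condition in Theorem \ref{thm:RH}(a) is open, so \eqref{eq:RH} holds with some $\tilde p>p$. Let $\tilde q<q$ be its conjugate exponent. We follow the proof of \cite[Theorem 4.13]{CFR}, which needs only this inequality and the fact that $\sigma_\beta$ is doubling on boundary balls.

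By H\"older's inequality, $g\in L^1(\omega^{x_0})$, so the Poisson integral $u$ is a well-defined solution. Let $M_\mu g(y)$ be the supremum of $\fint_B|g|\,d\mu$ over balls $B\ni y$ centered on $\partial\Omega$. By \cite[Lemma 4.10 and Section 6]{CFR}, $u^*\lesssim M_{\omega^{x_0}}g$. Inequality \eqref{eq:RH} gives $M_{\omega^{x_0}}g\lesssim(M_{\sigma_\beta}|g|^{\tilde q})^{1/\tilde q}$, and $M_{\sigma_\beta}$ is bounded on $L^{q/\tilde q}(\sigma_\beta)$ by doubling. This proves the estimate. By \cite[Lemma 4.11 and Section 6]{CFR}, a solution with zero exterior datum and $u^*\in L^1(\omega^{x_0})$ vanishes. Since $L^q(\sigma_\beta)\subset L^1(\omega^{x_0})$, uniqueness follows.

If \eqref{eq:qrange} fails, Theorem \ref{thm:RH} gives a domain with $d\omega^{x_0}/d\sigma_\beta\notin L^p(\sigma_\beta)$. By duality, some nonnegative $g\in L^q(\sigma_\beta)$ has $\int g\,d\omega^{x_0}=\infty$. By Harnack's inequality the same holds for every pole.
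\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Here $\tau=1-s$. By \eqref{eq:growth}, $k(y,\delta(y))\lesssim(r/\delta(y))^{s-\alpha}k(\xi,r)$ for $y\in B_r(\xi)$. By Ahlfors regularity, $|B_r(\xi)\cap\{\delta<t\}|\lesssim tr^d$. If $p\le(1-s)/s$, then $s+p(s-\alpha)<1$, and \eqref{eq:I} gives \eqref{eq:RH}.

If $p>\max\{1,(1-s)/s\}$, then $p\min\{s,1-s\}>1-s$. In example (III) we have $s-\gamma=\min\{s,1-s\}$. Taking $m$ close to $d$ and $\kappa$ small, the second exponent in \eqref{eq:lower} is negative. Hence $I(\R^n)=\infty$.
\end{proof}

\section{The geometric characterization}\label{sec:geom}

In this section $\Omega$ is a bounded open set with Ahlfors regular boundary. In Theorem \ref{thm:geom}, (b) clearly implies (c).

\subsection{Corkscrews imply the estimates}

We use the following result of David and Jerison \cite[Theorem 1 and p.~842]{DJ}. A detailed proof is in \cite[Theorem 2.4]{Bad}. The set is assumed connected there, but the construction does not use this; see also \cite[Section 3]{TT}.

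\begin{thm}\label{thm:DJ}
Let $O$ be an open set with Ahlfors regular boundary and two-sided corkscrews. For $\xi\in\partial O$ and small $r$ there is a Lipschitz domain $D\subset O\cap B_r(\xi)$ with $\mathcal H^{n-1}(\partial D\cap\partial O)\gtrsim r^{n-1}$. The Lipschitz character of $r^{-1}D$ is controlled uniformly.
\end{thm}

Assume (a). Then Theorem \ref{thm:DJ} applies both to $\Omega$ and to $\R^n\setminus\overline\Omega$, which have the same boundary.

\begin{lem}\label{lem:pieces}
Let $r$ be small, and let $u$ be admissible in $B_{10r}(\xi)$ with $k_u(\xi,r)=1$. There are sets $F^\pm\subset\Delta_r(\xi)$ with $\sigma(F^\pm)\gtrsim r^d$ such that, for all $t\le r$, we have $k_u(\cdot,t)\gtrsim1$ on $F^-$ and $k_u(\cdot,t)\lesssim1$ on $F^+$.
\end{lem}

\begin{proof}
Let $\xi=0$ and $r=1$. Take $D\subset\Omega\cap B_{1/2}$ from Theorem \ref{thm:DJ}, and a closed ball $B$ of radius comparable to $1$ with $2B\subset D$. Let $z$ be the solution in $D\setminus B$ with datum $\one_B$. Since $u\gtrsim1$ on $B$, we have $u\gtrsim z$, and so $k_u\gtrsim k_z$. We apply Theorem \ref{thm:local} to $z$ on a bounded number of balls covering $\partial D$. By \eqref{eq:max} and Chebyshev's inequality, $\inf_{t\le1}k_z(\cdot,t)\gtrsim1$ on at least half of $\partial D\cap\partial\Omega$. This gives $F^-$.

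Now take $D'\subset B_{1/2}\setminus\overline\Omega$ from Theorem \ref{thm:DJ}. Let $z'$ be the solution in $O=B_3\setminus\overline{D'}$ with datum $\one_{B_3^c}$. In $O$ we have $\LL(u\one_{B_4})\le C$ and $\LL(z'\one_{B_4})\ge c>0$. Also $u\lesssim1$ in $B_4$, and $u=0$ on $\overline{D'}$. By comparison $u\lesssim z'$ in $B_4$. Hence $k_u(\zeta,t)\lesssim k_{z'}(\zeta,t)+t^s$ for $\zeta\in B_1$ and $t\le1$. Applying \eqref{eq:max} to $z'$ along $\partial D'$ gives $F^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}, \textup{(a)} implies \textup{(b)}]
We use dyadic cubes on $\partial\Omega$ \cite{Chr}. Each cube $Q$ has diameter at most $C\ell(Q)$ and contains a surface ball $\Delta_{c\ell(Q)}(\zeta_Q)$. Cover $\Delta_r(\xi)$ by a bounded number of cubes $Q_0$ whose side is a small fixed multiple of $r$. Fix a sign and put $f(Q)=\pm\log k^{x_0}(\zeta_Q,\ell(Q))$.

By \eqref{eq:slow}, $f$ changes by at most a constant $C_1$ from a cube to its children. By Lemma \ref{lem:pieces}, there are $N,c_1>0$ such that each $Q\subset Q_0$ contains a set of measure at least $c_1\sigma(Q)$ that meets no cube $Q'\subset Q$ with $f(Q')>f(Q)+N$. The maximal cubes $Q'\subset Q$ with this property therefore have total measure at most $(1-c_1)\sigma(Q)$, and they satisfy $f(Q')\le f(Q)+N+C_1$. Iterating,
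\[
\sigma\Big(\Big\{\zeta\in Q_0:\sup_{\zeta\in Q\subset Q_0}f(Q)>f(Q_0)+j(N+C_1)\Big\}\Big)\le(1-c_1)^j\sigma(Q_0).
\]
This gives (b) for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}, existence of the limits]
Let $u=G^{x_0}$. By the density theorem, countably many of the sets $\partial D\cap\partial\Omega$ in the proof of Lemma \ref{lem:pieces} cover almost all of $\partial\Omega$. Fix one such $D$ and the corresponding function $z$. Almost every $\zeta\in\partial D\cap\partial\Omega$ has the following properties:
\begin{itemize}
\item it is a $\sigma$-density point of $\partial D\cap\partial\Omega$, and $\partial D$ has a tangent plane there;
\item $z/\delta_D^s$ has a positive finite non-tangential limit in $D$, where $\delta_D=\dist(\cdot,\partial D)$;
\item $k_u(\zeta,t)$ stays between two positive constants as $t\to0$, by (b).
\end{itemize}
By Ahlfors regularity the same plane is tangent to $\partial\Omega$. The cones on one side of it lie in $D$ near $\zeta$, and by the exterior corkscrew condition those on the other side lie in $\overline\Omega^c$. So non-tangential approach means the same in $D$ and in $\Omega$, and $\delta/\delta_D\to1$ along it.

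We show that $u/z$ has a non-tangential limit at $\zeta$, by a monotonicity argument like the one used for harmonic functions in \cite[Chapter 11]{CS}. For small $\rho$, let $u^\rho$ be the solution in $D\cap B_\rho(\zeta)$ with datum $u\one_{B_\rho(\zeta)^c}$. Then $u^\rho\le u^{\rho'}\le u$ for $\rho'<\rho$. By Theorem \ref{thm:BHP}, $u^\rho/z$ has a limit $m_\rho$ at $\zeta$. As $\rho\downarrow0$, $m_\rho$ increases to some $m$, which is finite because $u(x)\lesssim|x-\zeta|^s$.

Let $x\in D$ satisfy $|x-\zeta|=2\rho'<\rho/2$ and $\delta_D(x)\ge\rho'/N$, with $N\ge1$. The function $w=u^{\rho'}-u^\rho$ is zero or admissible for $D$ in $B_{\rho'}(\zeta)$. In $B_{\rho'/N}(x)$ it coincides with $u-u^\rho$, which is nonnegative in $\R^n$ and harmonic in that ball. Theorems \ref{thm:harnack} and \ref{thm:BHP} give
\[
0\le\frac{u(x)-u^\rho(x)}{z(x)}\le C_N\frac{k_w(\zeta,\rho')}{k_z(\zeta,\rho')}\le C_N'(m_{\rho'}-m_\rho)\le C_N'(m-m_\rho).
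\]
Letting $x\to\zeta$ and then $\rho\to0$, we get $u/z\to m$.

Thus $\dn u(\zeta)$ exists, and it is comparable to $k_u(\zeta,t)$ for small $t$. The functions $t^{-s}u(\zeta+t\,\cdot)$ are locally bounded, have uniformly small tails and converge a.e. So \eqref{eq:blowup} holds for $u$, which gives the limit of $\delta^sP^{x_0}$ as before. The BMO bound follows from (b).
\end{proof}

\subsection{The estimates imply corkscrews}

\begin{proof}[Proof of Theorem \ref{thm:geom}, \textup{(c)} implies \textup{(a)}]
Fix $\xi\in\partial\Omega$ and $r<\min\{r_0,\delta(x_0)\}/20$. Let $u$ be the multiple of $G^{x_0}$ with $k_u(\xi,r)=1$. Let $\vartheta>0$ be a small number to be chosen. Implicit constants will not depend on $\vartheta$.

\smallskip\noindent\textbf{Step 1:} Given $t_0\in(0,r)$, put $f=\log k_u(\cdot,t_0)$. By (c), $\fint_{\Delta_{2r}(\xi)}|f|\,d\sigma\lesssim1$, and
\[
|\log k_u(\zeta,t)|\le C+\fint_{\Delta_t(\zeta)}|f|\,d\sigma\qquad\forall\zeta\in\Delta_r(\xi),\ t\in(t_0,r).
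\]
The weak type bound for the maximal function gives a set $F\subset\Delta_r(\xi)$ with $\sigma(F)\gtrsim r^d$ and
\begin{equation}\label{eq:F}
k_u(\zeta,t)\approx1\qquad\forall\zeta\in F,\ t\in(t_0,r).
\end{equation}
The constants do not depend on $t_0$.

\smallskip\noindent\textbf{Step 2:} We find $\zeta_0\in F$ and $c(\vartheta)r\le\rho\le r/100$ such that every point of $\Delta_{4\rho}(\zeta_0)$ is within $\vartheta\rho$ of $F$. Let $\rho_j=(\vartheta/100)^jr$, $j\ge1$, and suppose that this fails for $\rho=\rho_j$ and all $\zeta_0\in F$. A maximal $10\rho_j$-separated subset of $F$ has at least $c(r/\rho_j)^d$ points. Each of them produces a surface ball of radius $\vartheta\rho_j/2$ inside
\[
S_j=\{\zeta\in\Delta_{2r}(\xi):\vartheta\rho_j/2\le\dist(\zeta,F)\le5\rho_j\},
\]
and these balls are disjoint. So $\sigma(S_j)\gtrsim\vartheta^dr^d$. The sets $S_j$ are disjoint, so this can happen for at most $C\vartheta^{-d}$ indices $j$. The constant $c(\vartheta)$ does not depend on $t_0$, and we take $t_0<\vartheta c(\vartheta)r$.

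\smallskip\noindent\textbf{Step 3:} Replacing $u$ by $\rho^{-s}u(\zeta_0+\rho\,\cdot)$, we may assume that $\zeta_0=0$ and $\rho=1$. The set $A=B_3\cap\{\delta\le\vartheta\}$ is covered by $C\vartheta^{-d}$ balls of radius $3\vartheta$ centered on $F$. By \eqref{eq:F} and Lemma \ref{lem:basic}(a),
\[
u\lesssim\vartheta^s\ \text{ in }A,\qquad\omega_u(A)\lesssim\vartheta^{-d}\vartheta^{n-s}=\vartheta^{1-s}.
\]
Suppose that $B_3\cap\Omega\subset A$. Then $u\lesssim\vartheta^s$ in $B_3$, and with $t=\vartheta^{1/2}$ we get
\[
1\lesssim k_u(0,t)\lesssim(\vartheta/t)^s+t^sk_u(0,1)\lesssim\vartheta^{s/2}.
\]
Suppose instead that $B_3\setminus\Omega\subset A$. The function $\tilde u=u+\Phi*(\one_{B_3}\omega_u)$ is nonnegative and harmonic in $B_3$, so $\tilde u\gtrsim k_u(0,1)\gtrsim1$ in $B_1$. With $t=\vartheta^{(1-s)/n}$, Lemma \ref{lem:basic}(a) and \eqref{eq:F} give
\[
1\lesssim\fint_{B_t}\tilde u\lesssim t^s+t^{2s-n}\vartheta^{1-s}=t^s+t^{2s}.
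\]
Both conclusions are false once $\vartheta$ is small enough, and we fix such a $\vartheta$. Then both $B_3\cap\Omega$ and $B_3\setminus\Omega$ contain a point with $\delta>\vartheta$. In the original variables, $B_{2r}(\xi)$ contains an interior and an exterior ball of radius $\vartheta c(\vartheta)r$. This proves the corkscrew conditions at all small scales, and hence, with a smaller constant, at all scales up to $\diam\Omega$.
\end{proof}

\end{document}
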